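# The Davey–Stewartson II equation in L²: large data on tori and the sharp focusing threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the defocusing Davey–Stewartson II equation is globally well-posed for all data in the critical space $L^2$, on every flat two-dimensional torus, and that its orbits are precompact. The same holds for the focusing equation below the mass $4\pi$ of the lump soliton, and precompactness fails at that mass on every torus. We deduce that the focusing equation on $\mathbb R^2$ is globally well-posed and scatters below the lump mass, which is sharp.

## 1. Introduction

The integrable Davey–Stewartson II equation is
$$
iu_t+\Box u=2\sigma\,\mathcal R(|u|^2)\,u,\qquad \Box=\partial_1^2-\partial_2^2. \tag{DS}
$$
We identify $\mathbb R^2$ with $\mathbb C$ and put $Q(n)=\operatorname{Re}(n^2)$. The multiplier $\mathcal R$ has symbol $m(n)=Q(n)/|n|^2$, with $m(0)=0$. On a torus, another real value of $m(0)$ changes solutions only by a time-dependent phase.

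The equation is defocusing for $\sigma=1$ and focusing for $\sigma=-1$. The mass $\|u\|_2^2$ is conserved and is invariant under the scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$. Put
$$
M_*=\infty\quad(\sigma=1),\qquad M_*=4\pi\quad(\sigma=-1).
$$
Here $4\pi$ is the mass of the stationary focusing solution $2/(1+|x|^2)$, called the lump.

### Previous results

On $\mathbb R^2$, Ghidaglia and Saut [GS] proved local well-posedness in $L^2$ and global existence for small mass. After work of Sung [S] and Perry [P1], Nachman, Regev and Tataru [NRT] proved global well-posedness and scattering for all $L^2$ data in the defocusing case.

For the focusing equation, global well-posedness was known under smallness assumptions. Ozawa [O] found a solution of mass $4\pi$ that blows up in finite time. The large-data construction of [LV] allows singular solutions.

On tori, Godet [G] proved local well-posedness in $H^s$ for $s>1/2$. Liu and Zheng [LZ] reached $s>0$ on rational tori and asked about irrational ones. Special solutions, such as finite-gap solutions, are known [GrS], but I know of no earlier global well-posedness theorem for periodic (DS). For related equations, see the small-mass global results in $H^s$, $s>0$, of [HK, LSW]. For the cubic NLS on the square torus, a perturbative theory in $L^2$ is impossible [Ki].

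### New results

Let $\mathbb T=\mathbb R^2/\Gamma$, where $\Gamma$ is any lattice. Let $P_{>N}$ be the sharp projection to frequencies $|n|>N$.

**Theorem 1.** For either sign, (DS) is locally well-posed in $L^2(\mathbb T)$, with uniqueness in the space $Y$ of Section 3. Mass is conserved and $H^s$ regularity persists for every $s\ge0$.

If $\|u_0\|_2^2\le M<M_*$, the solution is global. For all $t\in\mathbb R$ and $N'>N\ge|\mathbb T|^{-1/2}$ it satisfies
$$
\|P_{>N'}u(t)\|_2^2\le\|P_{>N}u_0\|_2^2+\frac{C(M,\Gamma)}{\log(N'/N)}, \tag{1}
$$
with a constant that is invariant under dilations of $\Gamma$. In particular the orbit is precompact in $L^2$. For every $T$, the solution map from $\{\|u_0\|_2^2<M_*\}$ to $C([-T,T];L^2)$ is real-analytic.

**Theorem 2.** If $u_0\in L^2(\mathbb R^2)$ and $\|u_0\|_2^2<M_*$, the solution of (DS) is global, belongs to $L^4(\mathbb R\times\mathbb R^2)$, and scatters in both time directions.

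The focusing case of Theorem 2 is new, and it is sharp by [O]. The defocusing case is due to [NRT] and receives a different proof here.

**Theorem 3.** On every torus, focusing (DS) has a smooth global solution of mass exactly $4\pi$ that tends to $0$ in measure as $t\to\infty$. Its orbit is not precompact in $L^2$, and $\|u(t)\|_{H^s}\to\infty$ for every $s>0$.

Thus $4\pi$ is the exact threshold for (1). I do not decide whether finite-time blow-up occurs on a torus at this mass.

### Method

The local theory uses an endpoint $L^4_tL^\infty_x$ estimate (Section 2) and the fact that the symmetrized nonlinearity is divisible by the resonance function (Section 3).

The global theory uses a conserved determinant of a Dirac operator (Sections 4 and 5). Its renormalized trace term is a logarithmic Sobolev norm, and the remainder is controlled by the mass. The use of determinants for a priori bounds follows [KVZ] and the work [BP, HKV] on the derivative NLS. A renormalized determinant for planar DS II appears in [P2].

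In Sections 2–5 and 7 we rescale so that $|\mathbb T|=1$, and constants may depend on $\Gamma$. Write $u=\sum_{n\in\Lambda}\hat u(n)e^{in\cdot x}$, where the dual lattice $\Lambda$ has covolume $4\pi^2$. We use the symmetry $u\mapsto\bar u(-t)$ and the Galilean symmetry
$$
u^{(k)}(t,x)=e^{-i(k\cdot x+tQ(k))}u(t,x+2t\bar k). \tag{2}
$$
For $k\in\Lambda$ it satisfies $|\widehat{u^{(k)}}(t,n)|=|\hat u(t,n+k)|$.

## 2. An endpoint Strichartz estimate on every torus

**Proposition 4.** If $\hat f$ is supported in a set of diameter at most $N$, where $N\ge1$, then
$$
\|e^{it\Box}f\|_{L^4([0,1];L^\infty(\mathbb T))}\lesssim N^{1/2}\|f\|_2 .
$$

Choose a basis of $\Lambda$. In its coordinates, $Q=-\pi k^TAk$ for $k\in\mathbb Z^2$, with $A$ real, symmetric and invertible. Let $X^\#$ denote the adjugate of a $2\times2$ matrix $X$.

For $w=(a,X,c)\in\mathbb R\times\mathrm{Sym}_2(\mathbb R)\times\mathbb R\cong\mathbb R^5$ and $0<y\le1$, define
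$$
p_w(Z)=a\det Z-\operatorname{tr}(X^\#Z)+c,
$$
$$
\|w\|_{t,y}=\max\bigl(|a|y,\ \|atA-X\|,\ |p_w(tA)|/y\bigr).
$$
This is a norm on $\mathbb R^5$. Let $\mathcal W$ be the set of nonzero integral $w$ with $ac=\det X$, and put
$$
\rho(t,y)=\min_{w\in\mathcal W}\|w\|_{t,y}\ge y.
$$
For $w\in\mathcal W$ with $a\ne0$, we have $p_w(Z)=a\det(Z-X/a)$.

The next lemma is in the spirit of the non-divergence estimates of [EMM].

**Lemma 5.** $|\{t\in[-1,1]:\rho(t,y)\le\delta\}|\lesssim\delta$, uniformly in $0<y\le1$ and $\delta>0$.

*Proof.* Fix $y_0>0$, and let $B$ be the best constant in this inequality for $y_0\le y\le1$. It is finite because $\rho\ge y_0$. We show that $B\lesssim1+\log(2+B)$ uniformly in $y_0$, which proves the lemma.

We may assume that $\delta$ is small. Then $\|w\|_{t,y}\le\delta$ forces $1\le|a|\le\delta/y$. Fix a dyadic $H\in[1,\delta/y]$ and put $\theta=Hy/\delta\le1$. Let $E_H$ be the set of $t\in[-1,1]$ having a *witness*, meaning a $w\in\mathcal W$ with $\|w\|_{t,y}\le\delta$ and $H\le|a|<2H$.

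Partition $[-1,1]$ into intervals $J$ of length $c_0/H$, with $c_0$ small. Let $\mathcal W_J$ be the set of witnesses of points of $J$. If $w,w'$ witness $t,t'\in J$, then
$$
X/a-X'/a'=(t-t')A+O(\delta/H).
$$
The integer
$$
\det(X-X')-(a-a')(c-c')=aa'\det(X/a-X'/a')
$$
is therefore $O((c_0+\delta)^2)$, so it vanishes. This has two consequences.

- (i) The matrix $(t-t')A$ is within $O(\delta/H)$ of a singular matrix. Hence $|t-t'|\lesssim\delta/H$, and $|E_H\cap J|\lesssim\delta|J|$.
- (ii) Differences of distinct elements of $\mathcal W_J$ belong to $\mathcal W$.

The polynomial $t\mapsto p_w(tA)$ has leading coefficient $a\det A$. So a single $w$ witnesses a set of measure $\lesssim(\delta y/H)^{1/2}\lesssim\theta^{1/2}\delta|J|$. The intervals with $\#\mathcal W_J\le\theta^{-1/4}$ thus contribute $O(\delta\theta^{1/4})$ to $|E_H|$.

Suppose instead that $\#\mathcal W_J>\theta^{-1/4}$, and let $s\in J$. Every $w\in\mathcal W_J$ has $\|asA-X\|\lesssim1$ and $p_w(sA)=a^{-1}\det(asA-X)$. Hence $\|w\|_{s,1/H}\lesssim1$. The pigeonhole principle in $\mathbb R^5$ and (ii) give $\rho(s,1/H)\lesssim\theta^{1/20}$. Since $y_0\le1/H\le1$, such intervals have total length $\lesssim\min(1,B\theta^{1/20})$. By (i),
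$$
|E_H|\lesssim\delta\bigl(\theta^{1/4}+\min(1,B\theta^{1/20})\bigr).
$$
Summing over dyadic $H$ gives $B\lesssim1+\log(2+B)$. ∎

*Proof of Proposition 4.* For symmetric $Z$ with $Y=\operatorname{Im}Z>0$, let
$$
\vartheta(Z,\zeta)=\sum_{k\in\mathbb Z^2}e^{i\pi k^TZk+2\pi ik\cdot\zeta}.
$$
We use two classical facts. First, by the theta transformation law [Mu, Ch. II, §5],
$$
\Theta(Z)=\sup_{\zeta\in\mathbb C^2}(\det Y)^{1/4}e^{-\pi(\operatorname{Im}\zeta)^TY^{-1}\operatorname{Im}\zeta}|\vartheta(Z,\zeta)|
$$
is invariant under $\mathrm{Sp}_4(\mathbb Z)$. Second, by Siegel reduction [Kl, §3], every orbit contains a point $Z'$ with $Y'\ge c_1I$, for an absolute $c_1>0$.

At such a point the triangle inequality gives $\Theta(Z')\lesssim(\det Y')^{1/4}$. Let $(E,F)$ be the lower block row of the symplectic matrix taking $Z$ to $Z'$. Then $\det Y'=\det Y/|\det(EZ+F)|^2$, so
$$
\sup_{\zeta\in\mathbb R^2}|\vartheta(Z,\zeta)|^2\lesssim|\det(EZ+F)|^{-1}.
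$$
Since $EF^T$ is symmetric, so is $E^\#F$. Thus $\det(EZ+F)=p_w(Z)$ with
$$
w=(\det E,-E^\#F,\det F)\in\mathcal W.
$$

We claim that $|p_w(tA+iyI)|\ge y\|w\|_{t,y}$. If $a\ne0$, the left side is $|a|\prod_{j=1}^2(b_j^2+y^2)^{1/2}$, where the $b_j$ are the eigenvalues of $tA-X/a$. If $a=0$, it is $|p_w(tA)-iy\operatorname{tr}X|$, and $|\operatorname{tr}X|=\|X\|$. The claim follows in both cases. By Lemma 5,
$$
\Bigl\|\sup_{\zeta\in\mathbb R^2}|\vartheta(tA+iyI,\zeta)|\Bigr\|_{L^{2,\infty}_t([-1,1])}\lesssim y^{-1/2}.
$$

Let $U$ be $e^{it\Box}$ composed with the multiplier $e^{-\pi y|k|^2/2}$. The theta function above is the convolution kernel of $UU^*$. The weak Young inequality $L^{2,\infty}*L^{4/3}\subset L^4$ gives $\|U\|_{L^2\to L^4L^\infty}\lesssim y^{-1/4}$. Take $y=N^{-2}$, and use (2) to move the support of $\hat f$ to the origin. ∎

## 3. Local well-posedness in $L^2$

For a function $F$ on an interval, put
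$$
\|F\|_V=\sup|F|+\sup_{s_0<s_1<\cdots<s_l}\Bigl(\sum_j|F(s_{j+1})-F(s_j)|^2\Bigr)^{1/2}.
$$
Following [HTT], for $I=[t_0,t_1]$ let $Y(I)$ consist of the functions
$$
u=\sum_nF_n(t)e^{i(n\cdot x-tQ(n))}
$$
with continuous coefficients and $\|u\|_Y^2=\sum_n\|F_n\|_V^2<\infty$. This Banach space embeds in $C(I;L^2)$. Finite Fourier sums are dense in it, and $\|e^{it\Box}f\|_Y=\|f\|_2$. We use the same norm for right-continuous coefficients.

We need the embedding $V^2_{-,rc}\subset U^4$ [HHK, Cor. 2.6]. It concerns right-continuous $L^2$-valued functions that vanish at $-\infty$ and have $2$-variation at most $1$. Each such function is a combination, with coefficients bounded in $\ell^1$, of step functions $\sum_j1_{[s_j,s_{j+1})}f_j$ satisfying $\sum\|f_j\|_2^4\le1$. Applying Proposition 4 on each step gives, on bounded time intervals,
$$
\|P_Su\|_{L^4_tL^\infty_x}\lesssim N^{1/2}\|P_Su\|_Y\qquad(\operatorname{diam}S\le N,\ N\gtrsim1). \tag{3}
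$$

*Remark.* By Hölder's inequality, (3) gives $\|u_1u_2u_3\|_{L^2_{t,x}}\lesssim(N_2N_3)^{1/2}\prod\|u_j\|_Y$ when $u_j$ has frequencies of size at most $N_j$. This extends to every torus the trilinear estimate on which [LZ] base their result for the septic hyperbolic NLS.

Define
$$
\mathcal N(u_1,u_2,u_3)=\sigma\bigl[\mathcal R(u_1\bar u_2)u_3+\mathcal R(u_3\bar u_2)u_1\bigr],\qquad
\mathcal I=-i\int_{t_0}^te^{i(t-s)\Box}\mathcal N\,ds .
$$
Abbreviate $\mathcal N(u)=\mathcal N(u,u,u)$, and likewise $\mathcal I(u)$.

**Proposition 6.** For $|I|\le1$, the operator $\mathcal I$ extends from finite Fourier sums to $Y(I)^3$, and
$$
\|\mathcal I(u_1,u_2,u_3)\|_Y\lesssim\|u_1\|_Y\|u_2\|_Y\|u_3\|_Y.
$$

*Proof.* A step function $\sum c_j1_{[s_j,s_{j+1})}$ has $V$ norm at most $3\|c\|_{\ell^2}$. By $\ell^2$ duality it therefore suffices to show
$$
\Bigl|\int_I\int_{\mathbb T}\mathcal N(u_1,u_2,u_3)\bar u_4\Bigr|\lesssim\prod_{j=1}^4\|u_j\|_Y
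$$
for finite Fourier sums with right-continuous coefficients $F^j_n$. Extend the coefficients by zero outside $[t_0,t_1)$, which increases their norms by at most a constant factor.

Up to sign, the integral equals
$$
\sum_{n_1-n_2+n_3=n_4}\bigl(m(\xi)+m(\eta)\bigr)\int_{\mathbb R}e^{it\Omega}F^1_{n_1}\overline{F^2_{n_2}}F^3_{n_3}\overline{F^4_{n_4}}\,dt,
$$
where
$$
\xi=n_1-n_2=n_4-n_3,\qquad \eta=n_3-n_2=n_4-n_1,\qquad \Omega=2\operatorname{Re}(\xi\eta).
$$
The terms with $\xi=0$ or $\eta=0$ are bounded by Cauchy–Schwarz. For the others, the formula $\cos2\alpha+\cos2\beta=2\cos(\alpha+\beta)\cos(\alpha-\beta)$ gives the key identity
$$
m(\xi)+m(\eta)=\Omega\,\frac{\xi\cdot\eta}{|\xi|^2|\eta|^2}. \tag{4}
$$

Insert a smooth dyadic partition $\chi(\xi/N_1)\chi(\eta/N_2)$, with $\chi$ supported in $\frac12\le|\cdot|\le2$. By symmetry assume $1\lesssim N_1\le N_2$. Tile the plane by squares of side $N_1/100$, and restrict each $n_j$ to a square $S_j$.

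*One quadruple of squares.* Put $L=N_1N_2$ and $F^\flat(t)=L\int_0^{1/L}F(t-s)\,ds$. Splitting $\mathbb R$ into progressions of step $h$ shows that $\|F-F(\cdot-h)\|_{L^2}\le h^{1/2}\|F\|_V$. Hence
$$
\|F^\flat\|_V\le\|F\|_V,\qquad \|F-F^\flat\|_{L^2}+L^{-1}\|\partial_tF^\flat\|_{L^2}\lesssim L^{-1/2}\|F\|_V .
$$

Write the product of the four coefficients as the product of their averages plus four terms, each containing a factor $F-F^\flat$. In the product of averages, use (4) and integrate by parts in $t$.

Every resulting term has one factor $F-F^\flat$ or $L^{-1}\partial_tF^\flat$, and three factors $F$ or $F^\flat$. By homogeneity its symbol is $b(\xi/N_1,\eta/N_2)$, where $b$ is one of two fixed functions in $C_c^\infty(\mathbb R^4)$. Writing $b$ as a Fourier integral replaces this symbol by spatial translations of the factors.

Now apply Hölder's inequality in $L^2_{t,x}\times L^\infty_tL^2_x\times(L^4_tL^\infty_x)^2$, together with (3). The quadruple contributes at most a constant times
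$$
L^{-1/2}N_1\prod_j\|P_{S_j}u_j\|_Y=(N_1/N_2)^{1/2}\prod_j\|P_{S_j}u_j\|_Y .
$$

*Summation.* In a contributing quadruple, each of the pairs $(S_1,S_4)$ and $(S_2,S_3)$ determines the other up to $O(1)$ choices. All $(n,n')$ in $S_1\times S_4$ or $S_2\times S_3$ satisfy $N_2/4\le|n-n'|\le4N_2$. Put
$$
A_{ij}(N)^2=\sum_{N/4\le|n-n'|\le4N}\|F^i_n\|_V^2\|F^j_{n'}\|_V^2 .
$$
By Cauchy–Schwarz the sum over squares is $\lesssim(N_1/N_2)^{1/2}A_{14}(N_2)A_{23}(N_2)$. Sum over $N_1\le N_2$. Then apply Cauchy–Schwarz in $N_2$, using $\sum_{N\text{ dyadic}}A_{ij}(N)^2\lesssim\|u_i\|_Y^2\|u_j\|_Y^2$. ∎

A *solution* of (DS) is a function that belongs to $Y(I)$ and satisfies
$$
u=e^{i(t-t_0)\Box}u(t_0)+\mathcal I(u)
$$
on every compact subinterval $I=[t_0,t_1]$ of its lifespan with $|I|\le1$. It satisfies (DS) in distributions, with the nonlinearity understood as $\lim_{N\to\infty}\mathcal N(P_{\le N}u)$.

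**Proposition 7.** For $R>0$ and $N\ge1$ there are $\varepsilon=\varepsilon(R)>0$ and $T=T(R,N)>0$ with the following property. Data with $\|u_0\|_2<R$ and $\|P_{>N}u_0\|_2<\varepsilon$ have a solution in $Y([0,T])$, depending real-analytically on $u_0$. Solutions are unique, preserve $H^s$ regularity for $s\ge0$, and conserve mass.

*Proof.* If two of the three inputs have frequencies at most $N$, Young's inequality for Fourier coefficients gives
$$
\|\mathcal I\|_Y\lesssim\|\mathcal N\|_{L^1L^2}\lesssim|I|N^2\prod\|u_j\|_Y.
$$
Suppose that $u,u'$ have $Y$ norm at most $2R$, and that $P_{>N}u,P_{>N}u'$ have $Y$ norm at most $2\varepsilon$. Splitting at frequency $N$ and using Proposition 6, we get
$$
\begin{aligned}
\|\mathcal I(u)\|_Y&\lesssim R\varepsilon^2+|I|N^2R^3,\\
\|\mathcal I(u)-\mathcal I(u')\|_Y&\lesssim(R\varepsilon+|I|N^2R^2)\|u-u'\|_Y.
\end{aligned}\tag{5}
$$
Choose $\varepsilon$ small and then $T$ small. The Duhamel map is then a contraction on the ball $\|u-e^{it\Box}u_0\|_Y\le\varepsilon$. The implicit function theorem gives analyticity.

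For any element of $Y$, we have $\|P_{>N}u\|_Y\to0$. So for given solutions, the Lipschitz constant $\theta$ in (5) is as small as we wish on all sufficiently short subintervals. This proves uniqueness.

Since $P_{>3^{j+1}}\mathcal I(P_{\le3^j}u)=0$, the same bound gives
$$
\|P_{>3^{j+1}}u\|_Y\le\|P_{>3^{j+1}}u(t_0)\|_2+\theta\|P_{>3^j}u\|_Y .
$$
For $s>0$, take $\theta<3^{-s}$. If $u(t_0)\in H^s$, then $\sum_j3^{2js}\|P_{>3^j}u\|_Y^2<\infty$, and so $u\in C_tH^s$. In particular smooth data give smooth solutions. These conserve mass because $\mathcal R(|u|^2)$ is real, and the general case follows by approximation. ∎

## 4. A conserved determinant

Fix $\kappa\in\mathbb C\setminus\Lambda$. Let $\mathcal H=e^{i\kappa\cdot x}L^2(\mathbb T)$, with orthonormal basis $e^{ip\cdot x}$, $p\in\kappa+\Lambda$. On $\mathcal H$ the operators
$$
D=\partial_1+i\partial_2,\qquad \bar D=\partial_1-i\partial_2
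$$
have symbols $ip$ and $i\bar p$. Their inverses belong to the Schatten classes $\mathfrak S_q$ for all $q>2$.

For smooth periodic $u,v$, regarded as multiplication operators, put
$$
K=D^{-1}u\bar D^{-1}v.
$$
Then $K\in\mathfrak S_q$ for all $q>1$. Thus $\det_2(1-K)=\prod_j(1-\lambda_j)e^{\lambda_j}$ is defined, where the $\lambda_j$ are the eigenvalues of $K$. We use standard facts on trace ideals from [Si].

The trace of $K$ diverges logarithmically. We renormalize it as
$$
\tau(u,v)=\sum_p\Bigl(K_{pp}+|p|^{-2}\int_{\mathbb T}uv\Bigr)=\sum_{n\in\Lambda}\omega(n)\hat u(n)\hat v(-n),
$$
where
$$
\omega(n)=\sum_p\Bigl(\frac1{|p|^2}-\frac1{p(\bar p-\bar n)}\Bigr)=\frac1{2\pi}\log(1+|n|)+O(1). \tag{6}
$$
To check the asymptotics, note that the summand is $O(|n||p|^{-3})$ for $|p|>2|n|$. In the range $|p|\le2|n|$, the first term gives the logarithm, while $\sum|p|^{-1}|p-n|^{-1}=O(1)$.

Define
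$$
\mathcal D(u,v)=e^{-\tau(u,v)}\det\nolimits_2(1-K).
$$

**Proposition 8.** If $u$ is a smooth solution of (DS), then $\mathcal D(u,\sigma\bar u)$ is constant in time.

*Proof.* By continuity it suffices to show that the time derivative vanishes whenever $\mathcal D\ne0$, that is, whenever $1-K$ is invertible.

Let $g,\tilde g$ be the mean-zero periodic solutions of $Dg=\bar D(uv)$ and $\bar D\tilde g=D(uv)$. Then $g+\tilde g=2\mathcal R(uv)$. For $v=\sigma\bar u$, equation (DS) reads $\partial_t(u,v)=\frac i2(\mathcal X+\tilde{\mathcal X})$, where
$$
\mathcal X=(\bar D^2u-2gu,\ -\bar D^2v+2gv),\qquad
\tilde{\mathcal X}=(D^2u-2\tilde gu,\ -D^2v+2\tilde gv).
$$
The differential of $\mathcal D$ is complex-linear in $(u,v)$, so we may treat the two fields separately.

The exchange $(u,D)\leftrightarrow(v,\bar D)$ takes $\mathcal X$ to $-\tilde{\mathcal X}$. It preserves $\det_2$, because $AB$ and $BA$ have the same nonzero eigenvalues with the same multiplicities. It preserves $\tau$ by a shift of the summation index in (6), because $\sum_p(|p|^{-2}-|p-n|^{-2})=0$. It therefore suffices to treat $\mathcal X$. Denote the derivative along $\mathcal X$ by a dot.

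Let $h$ be the function $\bar D(uv)=Dg$, and let $r$ be multiplication by $h$ followed by $D^{-1}$. Then $r\in\mathfrak S_4$. The Leibniz rule gives the operator identities
$$
[\bar D^2,u\bar D^{-1}v]=(\bar D^2u)\bar D^{-1}v-u\bar D^{-1}(\bar D^2v)+2h,\qquad [g,D^{-1}]=rD^{-1}.
$$
Consequently
$$
\dot K=B-2r(1-K),\qquad B=[\bar D^2-2g,K]. \tag{7}
$$
In particular $B\in\mathfrak S_4$. Since $K\in\mathfrak S_{4/3}$, the operators $KB$ and $Kr$ are trace class.

For $j\ge1$,
$$
(j+1)\operatorname{tr}(K^jB)=\operatorname{tr}[\bar D^2-2g,K^{j+1}]=0.
$$
Indeed, $[\bar D^2,K^{j+1}]$ has zero diagonal, while $g$ is bounded and $K^{j+1}$ is trace class. The meromorphic function $z\mapsto\operatorname{tr}(K(1-zK)^{-1}B)$ therefore vanishes identically. Hence
$$
\bigl(\log\det\nolimits_2(1-K)\bigr)^{\cdot}=-\operatorname{tr}\bigl(K(1-K)^{-1}\dot K\bigr)=2\operatorname{tr}(Kr).
$$

Next, $\int(\dot uv+u\dot v)=0$, so $\dot\tau=\sum_p\dot K_{pp}$. Both $[\bar D^2,K]$ and $r$ have zero diagonal. Also
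$$
\sum_{|p|\le R}[g,K]_{pp}=\sum_k\hat g(k)\sum_{|p|\le R}\bigl(K_{p-k,p}-K_{p,p+k}\bigr).
$$
We have $|K_{p,p+k}|\lesssim|p|^{-2}$ uniformly in $k$. The inner sum telescopes to a sum over the symmetric difference of two discs. It is $O(\log(2+|k|))$, and it tends to $0$ as $R\to\infty$. So the left side tends to $0$ by dominated convergence.

Now (7) gives $\dot\tau=2\operatorname{tr}(rK)$, and thus $\dot{\mathcal D}=0$. ∎

## 5. Bounds on the determinant and proof of Theorem 1

From now on $v=\sigma\bar u$, and we write $K_u$ for $K$.

**Lemma 9.** The eigenvalues of $K_u$ satisfy $\sum_j|\lambda_j|^2\lesssim\|u\|_2^4$.

*Proof.* Put $T_u=|D|^{-1/2}u|D|^{-1/2}$. The nonzero eigenvalues of $K_u$ are those of $UT_uU'T_v$, for certain unitary multipliers $U,U'$. By Weyl's inequality it suffices to prove the Cwikel-type bound $\|T_u\|_{\mathfrak S_4}\lesssim\|u\|_2$.

Let $\Pi_j$ project onto $2^j\le|p|<2^{j+1}$. It has rank $O(4^j)$ and vanishes for very negative $j$. For $j\ge k+2$,
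$$
\|\Pi_jT_u\Pi_k\|_{\mathfrak S_2}^2\lesssim2^{k-j}\sum_{2^{j-1}\le|n|\le2^{j+2}}|\hat u(n)|^2,
$$
and the case $k\ge j+2$ is symmetric. These blocks together have Hilbert–Schmidt norm $O(\|u\|_2)$.

A block with $|j-k|\le1$ has Hilbert–Schmidt norm $O(\|u\|_2)$ and operator norm $O(c_j)$, where $c_j=2^{-j}\sum_{|n|\le2^{j+3}}|\hat u(n)|$. Cauchy–Schwarz on dyadic shells gives $\sum_jc_j^2\lesssim\|u\|_2^2$. Each of the three diagonals is an orthogonal sum of blocks, so the fourth power of its $\mathfrak S_4$ norm is $\lesssim\sum_jc_j^2\|u\|_2^2\lesssim\|u\|_2^4$. ∎

To bound the determinant from below we must keep the eigenvalues away from $1$. The threshold $M_*$ enters only through the next lemma. Its defocusing case is the Liouville theorem for pseudo-analytic functions, as used in [NRT]. Its focusing case is an analogue, for rough complex potentials, of Bär's eigenvalue inequality [Ba].

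**Lemma 10.** Let $u\in L^2(\mathbb R^2)$ with $M=\|u\|_2^2<M_*$. If $\Psi=(\alpha,\beta)\in L^4(\mathbb R^2;\mathbb C^2)$ solves
$$
D\alpha=u\bar\beta,\qquad D\beta=\sigma u\bar\alpha,
$$
then $\Psi=0$.

*Proof.* Let $\mathcal C$ be convolution with $1/(2\pi z)$. The Hardy–Littlewood–Sobolev inequality gives
$$
\|\mathcal C(af)\|_p\lesssim_p\|a\|_2\|f\|_p\qquad(2<p<\infty). \tag{8}
$$
If $f\in L^4$ and $Df\in L^{4/3}$, then $f=\mathcal CDf$ by Liouville's theorem.

*Defocusing case.* The functions $\phi=\alpha\pm\beta$ satisfy $D\phi=\pm u\bar\phi=a\phi$ for some $a\in L^2$. Split $a=a_1+a_2$ with $a_1\in C_c^\infty$ and $\|a_2\|_2$ small. The function $\mathcal Ca_1$ is smooth and bounded, so $f=e^{-\mathcal Ca_1}\phi\in L^4$ satisfies $f=\mathcal C(a_2f)$. By (8), $f=0$.

*Focusing case.* Put $\Psi^\dagger=(\bar\beta,-\bar\alpha)$, so that $\Psi=\mathcal C(u\Psi^\dagger)$.

We first show that $\Psi\in L^p$ for $2<p\le4$. Split $u=u_1+u_2$ with $u_1\in C_c^\infty$ and $\|u_2\|_2$ small. Then $\mathcal C(u_1\Psi^\dagger)\in L^p\cap L^4$. The map $\Phi\mapsto\mathcal C(u_2\Phi^\dagger)$ is a contraction on both $L^4$ and $L^p\cap L^4$, which proves the assertion.

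Let $\rho=|\Psi|^2$. We claim that, in distributions,
$$
\Delta\log(\rho+\epsilon)\ge-|u|^2\qquad(\epsilon>0). \tag{9}
$$
Suppose first that $u$ and $\Psi$ are smooth. The equations give $\bar\Psi\cdot D\Psi=0$ and $|D\Psi|^2=|u|^2\rho$. Applying $\bar D$ to the first identity gives $\bar\Psi\cdot\Delta\Psi=-|u|^2\rho$. Therefore
$$
\bar D\rho=\bar\Psi\cdot\bar D\Psi,\qquad \Delta\rho=|\bar D\Psi|^2-|u|^2\rho.
$$
Thus $|\nabla\rho|^2\le\rho|\bar D\Psi|^2$, and (9) follows.

In general, take a disc $B$ on which $u$ has small $L^2$ norm. Choose $u_j\in C_c^\infty(B)$ converging to $1_Bu$ in $L^2$. The function $H=\Psi-\mathcal C(1_Bu\Psi^\dagger)\in L^4$ is holomorphic in $B$. By (8), the equations
$$
\Psi_j=H+\mathcal C(u_j\Psi_j^\dagger)
$$
have solutions $\Psi_j\to\Psi$ in $L^4$. In $B$ these solve the system with potential $u_j$, and they are smooth there by elliptic regularity. Passing to the limit proves (9) on $B$, and hence everywhere.

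Suppose $\Psi\ne0$. On a large disc choose an integrable $U$ with $\Delta U=|u|^2$. The subharmonic functions $\log(\rho+\epsilon)+U$ decrease, as $\epsilon\downarrow0$, to a limit that is not identically $-\infty$. So $\log\rho\in L^1_{\rm loc}$ and $\Delta\log\rho\ge-|u|^2$.

It follows that, for almost every $R\ge1$, the mean of $\log\rho$ on $|x|=R$ is at least $-\frac M{2\pi}\log R-C$. Choose $q\in(1,2]$ with $qM\le4\pi$. Jensen's inequality gives
$$
\int\rho^q\gtrsim\int_1^\infty R^{1-qM/(2\pi)}\,dR=\infty .
$$
This contradicts $\Psi\in L^{2q}$. ∎

As in [NRT], we apply concentration compactness to the static equation.

**Lemma 11.** For $M<M_*$ there is $\epsilon>0$ such that every smooth $u$ on $\mathbb T$ with $\|u\|_2^2\le M$ and $\|u\|_{H^{-2}}\le\epsilon$ satisfies
$$
\bigl|\log|\det\nolimits_2(1-K_u)|\bigr|\le C(M).
$$

*Proof.* If $|1-\lambda|\ge\epsilon$, then $\bigl|\log|(1-\lambda)e^\lambda|\bigr|\le C_\epsilon|\lambda|^2$. By Lemma 9 it suffices to exclude eigenvalues within $\epsilon$ of $1$.

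Suppose this fails for every $\epsilon$. Then there are $u_j\rightharpoonup0$ in $L^2$, of mass at most $M$, and eigenfunctions $K_{u_j}\alpha_j=\lambda_j\alpha_j$ with $\lambda_j\to1$. Define $\bar\beta_j=\lambda_j^{-1}\bar D^{-1}(\sigma\bar u_j\alpha_j)$. Then $\Psi_j=(\alpha_j,\beta_j)$ is smooth, $|\Psi_j|$ is periodic, and
$$
D\alpha_j=u_j\bar\beta_j,\qquad D\beta_j=\bar\lambda_j^{-1}\sigma u_j\bar\alpha_j. \tag{10}
$$
Normalize $\|\Psi_j\|_{L^4(\mathbb T)}=1$. Then $F_j=|u_j||\Psi_j|$ is bounded in $L^{4/3}(\mathbb T)$.

Fix $r_0$ so that discs of radius $r_0$ embed in $\mathbb T$, and put
$$
\mu_j=\sup_{x,\ 0<r\le r_0}r^{-1/2}\|\Psi_j\|_{L^2(B(x,r))}.
$$
Let $\mathcal M$ be the Hardy–Littlewood maximal operator. Then
$$
\int_{B(x,r)}F_j\lesssim_M\min\bigl(r^2\mathcal MF_j(x),\ r^{1/2}\mu_j\bigr).
$$
Apply Cauchy's formula to a cutoff of $\Psi_j$, and sum over dyadic $r$ as in Hedberg's inequality. This gives
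$$
|\Psi_j(x)|\lesssim\int_{B(x,r_0)}\frac{F_j(y)}{|x-y|}\,dy+\mu_j\lesssim_M(\mathcal MF_j(x))^{1/3}\mu_j^{2/3}+\mu_j .
$$
Taking $L^4$ norms shows that $\mu_j\gtrsim_M1$. Choose $x_j,r_j$ attaining at least half of $\mu_j$.

A sequence bounded in $L^4_{\rm loc}$, whose $D$-derivatives are bounded in $L^{4/3}_{\rm loc}\subset H^{-1/2}_{\rm loc}$, is bounded in $H^{1/2}_{\rm loc}$. It is therefore precompact in $L^2_{\rm loc}$. This allows passage to the limit in (10) when the potentials converge only weakly in $L^2_{\rm loc}$. After passing to a subsequence there are two cases.

If $r_j$ is bounded below, then $\Psi_j\to\Psi\ne0$ in $L^2_{\rm loc}$, with $D\alpha=\bar D\bar\beta=0$. This is impossible because $\alpha,\bar\beta\in\mathcal H$.

If $r_j\to0$, consider $r_j^{1/2}\Psi_j(x_j+r_jx)$ and $r_ju_j(x_j+r_jx)$. They satisfy (10), and these rescalings preserve the $L^4$ and $L^2$ norms respectively. Along a subsequence the first converges in $L^2_{\rm loc}$ to a nonzero $\Psi\in L^4(\mathbb R^2)$. The second converges weakly in $L^2_{\rm loc}$ to a potential of mass at most $M$. This contradicts Lemma 10. ∎

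**Proof of Theorem 1.** The local assertions are Proposition 7.

Let $u$ be a smooth solution of mass at most $M<M_*$. Fix $t$ in its lifespan and put $\nu(n)=|\hat u(t,n)|^2-|\hat u(0,n)|^2$. At any time $s$,
$$
\sum_{k\in\Lambda}\|u^{(k)}(s)\|_{H^{-2}}^2\lesssim M.
$$
So for all but $C(M)$ values of $k$, Lemma 11 applies to both $u^{(k)}(0)$ and $u^{(k)}(t)$. Call these $k$ good. For good $k$, Proposition 8 applied to $u^{(k)}$, together with (6), gives
$$
\Bigl|\sum_n\nu(n)\log(1+|n-k|)\Bigr|\le C(M). \tag{11}
$$

For $N\ge N_0(M)$, at least half of the $k\in\Lambda$ with $|k|\le N$ are good. Moreover, uniformly in $n$,
$$
\sum_{|k|\le N}\Bigl|\log\frac{1+|n-k|}{N+|n|}\Bigr|\lesssim N^2.
$$
Indeed, each term is $O(1)$ if $|n|\ge2N$, and otherwise the bound follows from the local integrability of the logarithm. Averaging (11) over the good $k$ with $|k|\le N$ yields
$$
\Bigl|\sum_n\nu(n)\log(N+|n|)\Bigr|\le C(M). \tag{12}
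$$
After enlarging $C(M)$, this holds for all $N\ge1$.

Let $\ell=\log(N'/N)$ and $\varphi(n)=\log\frac{1+|n|/N}{1+|n|/N'}$. Since $\sum\nu(n)=0$, (12) gives $|\sum\nu\varphi|\le2C(M)$. Also
$$
\ell\,1_{|n|>N'}-\log2\le\varphi(n)\le\ell\,1_{|n|>N}+\log2 .
$$
This proves (1) for smooth solutions. Approximating $u_0$ by its Fourier truncations and using continuous dependence gives (1) on the lifespan of any $L^2$ solution of mass at most $M$.

Choose $N$ and then $N'$ large. By (1), $\|P_{>N'}u(t)\|_2<\varepsilon(\sqrt M+1)$ throughout the lifespan, where $\varepsilon(\cdot)$ is the function from Proposition 7. That proposition then continues the solution by a fixed time step, forwards and backwards. So the solution is global, and the solution map is locally a finite composition of analytic maps. Tori of other areas follow by scaling. ∎

## 6. The plane: proof of Theorem 2

We use the standard local theory [GS]. If $\|e^{it\Box}u_0\|_{L^4(I\times\mathbb R^2)}$ is small enough, there is a unique solution in $C(I;L^2)\cap L^4_{t,x}$. It depends continuously on the data, conserves mass and preserves $H^k$ regularity.

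**Step 1: (1) holds on $\mathbb R^2$ for all $0<N<N'$.** By approximation we may assume $u\in C([0,T];H^3)$.

Let $\mathbb T_\lambda=\mathbb R^2/\lambda\mathbb Z^2$. Choose $\chi\in C_c^\infty((-\frac12,\frac12)^2)$ with $0\le\chi\le1$ and $\chi=1$ near $0$. Regard $J_\lambda f=\chi(\cdot/\lambda)f$ as a function on $\mathbb T_\lambda$. As $\lambda\to\infty$, uniformly for $f$ in compact subsets of $H^2(\mathbb R^2)$,
$$
\|\mathcal N(J_\lambda f)-J_\lambda\mathcal N(f)\|_{H^2(\mathbb T_\lambda)}\to0,\qquad \|P_{>N}J_\lambda f\|_2\to\|P_{>N}f\|_2 . \tag{13}
$$
For $f\in C_c^\infty$ this is convergence of Riemann sums in frequency, since the symbols are bounded and continuous off a null set. The general case follows by density. Indeed, the algebra constant of $H^2(\mathbb T_\lambda)$ is bounded for $\lambda\ge1$, so all the maps involved are uniformly Lipschitz on bounded sets.

The commutator $[\Box,\chi(\cdot/\lambda)]u$ is $O(\lambda^{-1})$ in $L^\infty_tH^2$. Hence $J_\lambda u$ solves (DS) on $\mathbb T_\lambda$ up to an error that is $o(1)$ in $L^\infty_tH^2$. Let $u_\lambda$ be the solution with data $J_\lambda u_0$ given by Theorem 1. Gronwall's inequality and a continuity argument give
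$$
\sup_{0\le t\le T}\|u_\lambda(t)-J_\lambda u(t)\|_{H^2}\to0.
$$
The constant in (1) is the same for all $\mathbb T_\lambda$, so (13) lets us pass to the limit.

**Step 2: global existence.** The Strichartz and Bernstein inequalities give
$$
\|e^{is\Box}u(t)\|_{L^4([-T,T]\times\mathbb R^2)}\lesssim\|P_{>N'}u(t)\|_2+T^{1/4}(N')^{1/2}\|u_0\|_2 .
$$
By Step 1, suitable $N'$ and $T$ make this small uniformly over the lifespan. So $u$ is global.

**Step 3: scattering.** We argue as in [BC]. Since $m$ is even and homogeneous of degree zero, the pseudoconformal transform
$$
\tilde u(t,x)=t^{-1}e^{iQ(x)/(4t)}u(-1/t,x/t)
$$
solves (DS) on $[-1,0)$. It has the same mass as $u$, so by Step 2 and uniqueness it extends past $t=0$. Therefore
$$
\|u\|_{L^4([1,\infty)\times\mathbb R^2)}=\|\tilde u\|_{L^4([-1,0)\times\mathbb R^2)}<\infty.
$$
Negative times are symmetric. Thus $\mathcal N(u)\in L^{4/3}(\mathbb R\times\mathbb R^2)$. By the dual Strichartz estimate, $e^{-it\Box}u(t)$ converges in $L^2$ as $t\to\pm\infty$. ∎

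## 7. Sharpness on tori: proof of Theorem 3

We construct an elliptic-function analogue of Taimanov's planar solutions [T]. Write $\partial=\partial_z$. With $u(t)=2q(2t)$, the focusing equation becomes
$$
q_s=i(\partial^2+\bar\partial^2)q+2i(\gamma+\bar\gamma)q,\qquad \bar\partial\gamma=\partial|q|^2, \tag{14}
$$
with $\gamma$ periodic of mean zero. A nonzero mean of $\gamma$ can be removed by a time-dependent phase. If $q$ is periodic up to a fixed unitary character of $\Gamma$, then (2) with a suitable $k\in\mathbb R^2$ makes it periodic. We therefore allow both freedoms.

Let $\wp,\zeta,\sigma_\Gamma$ be the Weierstrass functions of $\Gamma$. For $a\notin\Gamma$, Hermite's function
$$
\Phi_a(z)=\frac{\sigma_\Gamma(z+a)}{\sigma_\Gamma(z)}e^{-\zeta(a)z}
$$
satisfies Lamé's equation $\Phi_a''-2\wp\Phi_a=\wp(a)\Phi_a$.

By Legendre's relation there is $c\in\mathbb C$ such that $\zeta(z+\varpi)-\zeta(z)=c\varpi+\pi\bar\varpi$ for $\varpi\in\Gamma$. Translation by $\varpi$ multiplies $\Phi_a$ by $\exp((c\varpi+\pi\bar\varpi)a-\zeta(a)\varpi)$. This multiplier has modulus $e^{-\operatorname{Re}(\varpi Z(a))}$, where
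$$
Z(a)=\zeta(a)-ca-\pi\bar a.
$$

**Choice of parameters.** We claim there are $a,b\notin\Gamma$, distinct modulo $\Gamma$, with
$$
Z(a)=Z(b),\qquad \operatorname{Im}\wp(a)\ne\operatorname{Im}\wp(b).
$$
For real $\theta$, choose $a_*$ with $\wp(a_*)+c=\pi e^{i\theta}$. Since $\wp'^2$ is a cubic polynomial in $\wp$, the quantity $e^{-i\theta}\wp'(a_*)^2$ is a trigonometric polynomial in $\theta$. It contains $e^{2i\theta}$ but not $e^{-2i\theta}$, so we can fix $\theta$ for which it is not real.

The kernel of $dZ$ at $a_*$ is spanned by $ie^{-i\theta/2}$. By the choice of $\theta$, $d\operatorname{Im}\wp$ does not vanish on it. So $(Z,\operatorname{Im}\wp)$ is an immersion at $a_*$, and it is injective on a small disc about $a_*$.

The Jacobian of $Z$ is $|\wp+c|^2-\pi^2$, which takes both signs on this disc. An injective continuous map of a disc into the plane has constant local degree, so $Z$ is not injective there. This proves the claim.

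**The solution.** Put $f=e^{is\wp(a)}\Phi_a$ and $g=e^{is\wp(b)}\Phi_b$. Both solve $\phi_s=i(\phi''-2\wp\phi)$. Define
$$
S=|f|^2+|g|^2,\qquad W=fg'-gf',\qquad q=W/S,\qquad \gamma=\partial^2\log S-\wp .
$$

The functions $f,g$ have no common zero. At $z=0$ they have simple poles, and Lamé's equation forces their constant Laurent coefficients to vanish. Hence, near $0$, $zW$ is holomorphic and $|z|^2S$ is smooth and positive. It follows that $q$ and $\gamma$ are smooth everywhere. Since $Z(a)=Z(b)$, the functions $\partial\log S$ and $\gamma$ are periodic, and $q$ is periodic up to a fixed unitary character.

Off $\Gamma$ we have $|q|^2=\partial\bar\partial\log S$, which gives the second equation in (14). For the first, put $W_1=f'g''-g'f''$. Direct differentiation gives
$$
\begin{aligned}
W_s&=i(W''-2W_1-4\wp W),\\
S_s&=i\bigl(\partial^2S-\bar\partial^2S-2(\wp-\bar\wp)S\bigr),
\end{aligned}
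$$
and
$$
S^2\bigl(\partial^2+\bar\partial^2+2\gamma+2\bar\gamma\bigr)q=W''S-2W'\partial S+W(\partial^2S+\bar\partial^2S)-2(\wp+\bar\wp)WS .
$$
After substitution, the first equation in (14) reduces to
$$
W\partial^2S-W'\partial S+W_1S=0.
$$
This holds because $W\phi''-W'\phi'+W_1\phi=0$ for $\phi=f$ and for $\phi=g$.

In distributions on $\mathbb T$ we have $\bar\partial(\partial\log S)=|q|^2-\pi\delta_0$. So $\|q\|_2^2=\pi$ and $\|u\|_2^2=4\pi$.

Finally, $|q|=|h'|/(1+|h|^2)$, where $h=e^{is(\wp(b)-\wp(a))}\Phi_b/\Phi_a$. The modulus of the exponential tends to $0$ or $\infty$ as $s\to\infty$. Hence $q\to0$ almost everywhere, and $u\to0$ in measure. Since the mass is constant, $u(t_j)$ cannot converge in $L^2$ along any sequence $t_j\to\infty$. By Rellich's theorem, every Sobolev norm of positive order tends to infinity. ∎
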